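\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Hh}{\dot H^{1/2}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The 3D cubic NLS with radial $L^2$ data]{Global existence and scattering for the three dimensional cubic NLS with radial $L^2$ data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct global weak solutions of the defocusing equation
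\[iu_t+\Delta u=|u|^2u\]
on $\R^3$ for every radial datum in $L^2$, half a derivative below the scaling-critical regularity, and prove that they scatter in $L^2$. These solutions are limits of smooth ones. The main step is to show that smooth radial solutions satisfy the local smoothing estimate, and a local $L^3_{t,x}$ estimate, with bounds that depend on the solution only through its mass. We treat the radial equation as a perturbation of the integrable cubic equation on the line, and control the perturbation by Morawetz inequalities built from the Zakharov--Shabat Riccati equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns radial solutions of the defocusing cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\begin{cases} iu_t+\Delta u=|u|^2u,\\ u(0)=u_0\in L^2(\R^3).\end{cases}
\end{equation}
The cube of an $L^2$ function need not be locally integrable, so part of the problem is to show that the equation has a meaning.

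\begin{definition}
A \emph{global weak solution} of \eqref{NLS} is a weakly continuous map $u:\R\to L^2(\R^3)$, with $u(0)=u_0$, that lies in $L^3_{\rm loc}(\R\times\R^3)$ and satisfies the equation in the sense of distributions. It \emph{scatters} if there are $u_\pm\in L^2$ with $\|u(t)-e^{it\Delta}u_\pm\|_{L^2}\to0$ as $t\to\pm\infty$.
\end{definition}

Schwartz data give global solutions in $C^1(\R;\mathcal S(\R^3))$, which we call \emph{Schwartz solutions}; see \cite{Caz,TaoBook}. They conserve the mass and the energy,
\[
M(u)=\int_{\R^3}|u|^2\,dx,\qquad E(u)=\int_{\R^3}\tfrac12|\nabla u|^2+\tfrac14|u|^4\,dx .
\]
The equation is invariant under
\begin{equation}\label{scaling}
u\mapsto u_\lambda(t,x)=\lambda u(\lambda^2t,\lambda x),\qquad\text{for which}\qquad M(u_\lambda)=\lambda^{-1}M(u).
\end{equation}
The invariant Sobolev space is $\Hh$, so $L^2$ data are supercritical. Before stating our results we recall what is known on each side of this threshold, and the facts about the one dimensional equation on which the proof rests.

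\subsection{Subcritical and Critical Data}
Local well-posedness in $H^\alpha$ for $\alpha\ge\frac12$ is due to Cazenave and Weissler \cite{CW}. Ginibre and Velo \cite{GV} proved scattering in $H^1$, using the Morawetz inequality of Lin and Strauss \cite{LS}. Bourgain \cite{Bou} went below the energy space, and Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} reached $\alpha>\frac45$ with their interaction Morawetz inequality. The whole range $\alpha>\frac12$ was obtained by Dodson \cite{Dod} for radial data and recently by Su and Zhao \cite{SZ} in general; see also \cite{MMSZ}. At $\alpha=\frac12$, Kenig and Merle \cite{KM} showed that solutions which stay bounded in $\Hh$ scatter. Scattering for radial data in $\Hh$ is the subject of the recent preprint \cite{Rad}.

Both Morawetz inequalities just mentioned have $\sup_t\|u(t)\|_{\Hh}$ on the right-hand side. They give no information about rougher solutions.

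\subsection{Supercritical Data and Local Smoothing}
For $0<\alpha<\frac12$ the problem is ill-posed in $H^\alpha$, and this norm admits no a priori bound even for short times \cite{CCT,AC}. Solutions have been constructed in this range for randomized data \cite{BOP,Cam,SSW}, and for outgoing radial data \cite{BDSW}.

For general data one can try a compactness argument, but conservation of mass supplies neither compactness nor integrability of the nonlinearity. For KdV, Kato \cite{Kato} overcame this with a local smoothing identity that holds for the nonlinear flow, and so obtained global weak solutions for all data in $L^2$. The linear Schr\"odinger flow is also locally smoothing, by half a derivative \cite{CS,Sjo,Vega}. However, the multiplier responsible is nonlocal, and its commutator with the nonlinearity has no evident sign. The $L^2$ theory of NLS therefore relies on the equation being mass-subcritical or mass-critical, as in \cite{Tsu,CW} and in Tao's construction of radial weak solutions for the focusing mass-critical equation \cite{TaoWeak}. To our knowledge it has been open whether \eqref{NLS} has a solution for every radial $L^2$ datum, and whether its solutions obey any smoothing estimate at the level of the mass.

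\subsection{The Cubic NLS in $\R$}
If $u$ is radial then $U=ru$ satisfies
\begin{equation}\label{U}
iU_t+U_{rr}=2g|U|^2U,\qquad g(r)=\frac1{2r^2},\qquad r>0 .
\end{equation}
Regarding a radial NLS as one dimensional away from the origin is familiar from the study of blowup on spheres \cite{Rap,HR}. For constant $g$, equation \eqref{U} is completely integrable \cite{ZS,AKNS}. In particular, if $\mu$ solves the Riccati equation
\begin{equation}\label{Ric}
\mu_r=k\mu-U+g\bar U\mu^2
\end{equation}
with a parameter $k>0$, then $\bar U\mu$ is a conserved density. The corresponding conserved quantities control low regularity norms \cite{KVZ,KT}. The idea of using such densities and their currents to prove local smoothing is taken from Killip and Vi\c san \cite{KV} and Harrop-Griffiths, Killip and Vi\c san \cite{HKV}, who treat exactly integrable equations. In \eqref{U} the coupling is neither constant nor bounded.

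\subsection{Main Results}

\begin{theorem}\label{main}
Let $u_0\in L^2(\R^3)$ be radial. Then \eqref{NLS} has a global weak solution $u$ that scatters in both time directions, belongs to $L^2(\R;H^{1/2}_{\rm loc}(\R^3))$, and satisfies $M(u(t))\le M(u_0)$ for all $t$.

More precisely, let $u^n$ be any radial Schwartz solutions with $u^n(0)\to u_0$ in $L^2$. Then a subsequence converges to such a solution, weakly in $L^2$ at every time.
\end{theorem}

This follows from a priori bounds in which the energy does not appear. Fix $\zeta\in C_c^\infty(\{|x|<2\})$.

\begin{theorem}[Local smoothing from the mass]\label{apriori}
Let $u$ be a radial Schwartz solution with mass $M$. Then for every $R>0$,
\begin{equation}\label{LS}
\int_\R\Big(\|\zeta(\cdot/R)u(t)\|_{\Hh(\R^3)}^2+\int_{|x|\le R}|u(t,x)|^3\,dx\Big)dt\lesssim M(M+R).
\end{equation}
Moreover, for an absolute constant $C_0$,
\begin{equation}\label{ext}
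\big\||u|^3\big\|_{L^1_tL^2_x(\R\times\{|x|\ge C_0M\})}\lesssim M^{1/2}.
\end{equation}
\end{theorem}

For $R\ge M$, the smoothing bound in \eqref{LS} is the one obeyed by the linear flow.

\begin{remark}
We do not claim that the solution in Theorem \ref{main} is unique, or that it conserves mass. The mass inequality does imply that $u(t)\to u_0$ strongly in $L^2$ as $t\to0$.
\end{remark}

We outline the proof of Theorem \ref{apriori}. The Lin--Strauss functional $\int b\Im(\bar UU_r)\,dr$ is not bounded by the mass, so it must be cut off at some frequency $k$. We do this by replacing $\Im(\bar UU_r)$ with $k^2\Im(\bar U\mu)$. Because of integrability, every source term in the resulting identity carries a derivative of $g$, and the leading one has a favorable sign. The cutoff is available at radius $r$ once $k\gg M/r^2$. To keep the functional bounded by the mass we therefore need a weight $b\sim r^2$ near the origin. This weight has $b'''=0$, so the usual linear error vanishes there.

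The inequality so obtained is logarithmically too weak to place $u$ in $L^3$ near the origin. We close this gap with a second, local inequality, used at each radius during the times when the nearby mass is small.

\section{Preliminaries}

We write $X\lesssim Y$ for $X\le CY$ with an absolute constant $C$, and indicate other dependencies by subscripts. We put $\jb r=(1+r^2)^{1/2}$. From here until Theorem \ref{apriori} is deduced by scaling, the parameters $s,k,R,\rho,\Lambda$ are powers of $2$, $u$ is a radial Schwartz solution, and $U=ru$. Integrals with no displayed variable are taken in $r$ over $(0,\infty)$.

For a radial function $f$, the $\Hh(\R^3)$ norm is a constant multiple of the $\Hh(\R)$ norm of the odd extension of $rf$. Functions supported away from $r=0$ are extended by zero unless we say otherwise. On the line we will use
\begin{equation}\label{GN}
\|f\|_{L^p}^p\lesssim\|f\|_{L^2}^2\|f\|_{\Hh}^{p-2},\qquad p=3,4,6 .
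\end{equation}

\begin{lemma}[Linear Estimates]\label{linear}
Let $W,S,F$ be odd in $r\in\R$, with $S$ supported in $|r|\le8$, and suppose $iW_t+W_{rr}=S+F$ on an interval $I\ni0$. Then, uniformly in $I$,
\begin{gather*}
\Big\|\int_Ie^{-it\partial_r^2}S\,dt\Big\|_{L^2}\lesssim\|S\|_{L^2_tH^{-1/2}},\\
\|W\|_{L^4_tL^\infty}\lesssim\|W(0)\|_{L^2}+\|S\|_{L^2_tH^{-1/2}}+\|F\|_{L^1_tL^2}.
\end{gather*}
\end{lemma}

The first bound is dual to linear local smoothing for radial functions on $\R^3$. The second follows from it, the one dimensional Strichartz estimates, and the Christ--Kiselev lemma; see \cite{TaoBook}.

\subsection{Weights}
For $y>0$ define
\[
\phi(y)=\exp\Big(-\frac52\int_0^y\Big(1-\frac2x\Big)_+^5\frac{dx}x\Big),\qquad
\beta(y)=\int_0^yx\phi(x)\,dx,\qquad \omega=\phi^{3/5}.
\]
Then $\phi\in C^5$, $\phi=1$ on $(0,2]$, $\phi\sim\jb y^{-5/2}$, and
\begin{equation}\label{phi}
0\le-y\phi'\le\tfrac52\phi .
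\end{equation}
The function $\psi=\sqrt{-\omega'}$ is $C^1$, is positive exactly on $(2,\infty)$, and obeys $|\psi|+|\psi'|\lesssim y^{-5/4}$.

Our Morawetz weights are $b_s(r)=\beta(r/s)-\frac14\beta(2r/s)$. They are bounded and nondecreasing, vanish for $r\le s$, and telescope:
\begin{equation}\label{tele}
\sum_{s\le R}s^2b_s(r)=R^2\beta(r/R).
\end{equation}
Since $s^2b_s'=r\phi(r/s)-r\phi(2r/s)$, we have, with $z=(1-s/r)_+$,
\begin{equation}\label{bs}
b_s\sim z^7,\qquad b_s'\sim z^6s^{1/2}r^{-3/2},\qquad |b_s^{(j+1)}|\lesssim (zr)^{-j}b_s'\quad(1\le j\le3).
\end{equation}
Finally, set
\[
\omega_R(r)=\omega(r/R),\qquad w_R(r)=R^{1/2}r^{-3/2}\mathbf 1_{r\ge2R},\qquad m_R(t)=\int\omega_R|U|^2 .
\]
We allow $R=\infty$, with $\omega_\infty=1$ and $w_\infty=0$. Note that $w_R\lesssim b_R'$, and that $m_s\le m_R\le M$ for $s\le R$.

\subsection{The Riccati Equation}
Let $\ep_0>0$ be a small and $\Lambda_0$ a large absolute constant. They are fixed by the proofs in this section and the next.

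\begin{definition}
Let $0<\ep\le\ep_0$. The pair $(s,k)$ is \emph{$\ep$-admissible} at time $t$ if
\[
ks\ge\Lambda_0\qquad\text{and}\qquad m_s(t)\le\ep^2ks^2 .
\]
We then write $\delta(r)=\ep^2(s/r)^{1/2}$. The word \emph{admissible} alone means $\ep_0$-admissible.
\end{definition}

As $ks$ is large, $\omega_R$ and each power of $r$ used below change by a factor of at most $e^{k|r-y|/8}$ between points $r,y\ge s$. Hence convolution with $ke^{-k|\cdot|/4}$ is bounded on $L^2([s,\infty))$ with such weights. We use this freely.

\begin{lemma}\label{riccati}
Let $(s,k)$ be $\ep$-admissible. Then \eqref{Ric} has a unique solution $\mu$ on $[s,\infty)$ that tends to zero at infinity. It is rapidly decreasing in $r$ and $C^1$ in $t$. Put
\[
Z=k\mu,\qquad D=U-Z,\qquad P=g|Z|^4,\qquad G=|Z_r|^2+P .
\]
Then, for $r\ge s$,
\begin{gather}
g|\mu|^2\lesssim\delta,\qquad |Z(r)|\lesssim k\int_r^\infty e^{-k(y-r)}|U(y)|\,dy,\label{mu}\\
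kg|U||\mu|^2\lesssim\sqrt{\delta G},\qquad k^2|D|^2\lesssim G\lesssim k^2(|U|^2+|Z|^2).\label{D}
\end{gather}
\end{lemma}

\begin{proof}
Cauchy--Schwarz and admissibility give
\begin{equation}\label{L1}
\int_s^\infty e^{-k|r-y|/4}|U(y)|\,dy\lesssim\ep s^{1/4}r^{3/4}=r\sqrt{\delta(r)},\qquad r\ge s.
\end{equation}
Consequently the map
\[
\mu\mapsto\int_r^\infty e^{-k(y-r)}\big(U-g\bar U\mu^2\big)(y)\,dy
\]
preserves a ball $\{|\mu|\le Cr\sqrt\delta\}$, and has Lipschitz constant $O(\ep^2)$ there in the corresponding weighted supremum norm. Its fixed point solves \eqref{Ric} and obeys \eqref{mu}, so it decreases rapidly. It is $C^1$ in $t$ by the implicit function theorem. The difference of two decaying solutions satisfies $f_r=(k+o(1))f$ as $r\to\infty$, and so vanishes.

By \eqref{Ric} we have $kD=-Z_r+kg\bar U\mu^2$, and by \eqref{mu} we have $kg|U||\mu|^2\lesssim\sqrt{\delta P}+\delta k|D|$ and $P\lesssim\delta k^2|Z|^2$. These imply \eqref{D}.
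\end{proof}

By uniqueness, $\mu$ does not depend on $s$ or $\ep$. We write $Z_k,D_k,G_k$ when $k$ varies. One may think of $Z_k$ as a nonlinear projection of $U$ to frequencies below $k$. The next lemma supports this view.

\begin{lemma}\label{compare}
If $(R,k)$ is admissible and $k\le k'$, then $\int w_RG_k\lesssim\int w_RG_{k'}$.
\end{lemma}

\begin{proof}
The difference $f=Z_k-Z_{k'}$ decays and, by \eqref{Ric} and \eqref{D}, satisfies
\[
f_r-kf=-kD_{k'}-\partial_rZ_{k'}+kg\bar U\mu_k^2=O\big(\sqrt{G_{k'}}+\ep_0\sqrt{G_k}\big).
\]
Thus $\int w_R(|f_r|^2+k^2|f|^2)\lesssim\int w_R(G_{k'}+\ep_0^2G_k)$. Wherever $|Z_k|\ge2|Z_{k'}|$ we have $g|Z_k|^4\le4g|Z_k|^2|f|^2\lesssim k^2|f|^2$. So $G_k\lesssim G_{k'}+|f_r|^2+k^2|f|^2$ everywhere, and we absorb the $\ep_0^2$ term.
\end{proof}

\section{Morawetz--Riccati Inequalities}

For admissible $(s,k)$ and $s\le R\le\infty$, define the action
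\[
\A(s,k,R)=k^2\int b_s\,\omega_R\Im(\bar U\mu).
\]
In this section we bound $\frac d{dt}\A$ from below and $|\A|$ from above.

\subsection{The Approximate Conservation Law}

\begin{lemma}\label{identity}
Let $\sigma=\bar U\mu$ and $\LL=\partial_r-k-2g\sigma$. Then
\begin{equation}\label{law}
\partial_t\Im\sigma=-\partial_rJ+\Re(\bar U\nu),
\end{equation}
where
\begin{equation}\label{J}
J=2|\mu_r|^2-\tfrac12(|\mu|^2)_{rr}+g\Re(\sigma^2-2\bar\sigma\bar\mu\mu_r)+(g|\mu|^2\Re\sigma)_r ,
\end{equation}
and $\nu$ has at most polynomial growth and satisfies
\begin{equation}\label{nu}
\LL\nu=g'\big[2|U|^2\mu-(k\bar U-\bar U_r)\mu^2\big].
\end{equation}
\end{lemma}

\begin{proof}
Write $U_t=iN$ with $N=U_{rr}-2g|U|^2U$. Differentiating \eqref{Ric} in time gives $\LL(-i\mu_t)=-N-g\bar N\mu^2$. Let $T=T_0+T_1\mu+T_2\mu^2$, where
\[
T_0=-kU-U_r,\qquad T_1=k^2-2g|U|^2,\qquad T_2=g(k\bar U-\bar U_r).
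\]
After eliminating $\mu_r$ by \eqref{Ric}, $\LL T$ is a polynomial in $\mu$. Its cubic coefficient vanishes, and the coefficients of $1$, $\mu$, $\mu^2$ are
\begin{align*}
\partial_rT_0-kT_0-UT_1&=-N,\\
\partial_rT_1-2UT_2-2g\bar UT_0&=-2g'|U|^2,\\
\partial_rT_2+kT_2-g\bar UT_1&=g'(k\bar U-\bar U_r)-g\bar N .
\end{align*}
Hence $\nu=-i\mu_t-T$ satisfies \eqref{nu}. Using \eqref{Ric} again,
\[
-i\sigma_t-\bar U\nu=-\bar N\mu+\bar UT=\partial_r\big[(k\bar U-\bar U_r)\mu-|U|^2\big]
=-\partial_r\big[-2\bar U\mu_r+g\sigma^2+\sigma_r\big].
\]
Take real parts. Since $\bar U=k\bar\mu-\bar\mu_r+g\bar\sigma\bar\mu$, we have
\begin{align*}
-2\Re(\bar U\mu_r)&=2|\mu_r|^2-k(|\mu|^2)_r-2g\Re(\bar\sigma\bar\mu\mu_r),\\
\Re\sigma&=k|\mu|^2-\tfrac12(|\mu|^2)_r+g|\mu|^2\Re\sigma ,
\end{align*}
and \eqref{law} follows.
\end{proof}

For constant $g$ we would have $\nu=0$, and \eqref{law} would be a classical conservation law.

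\subsection{Monotonicity}

\begin{proposition}\label{mono}
Let $(s,k)$ be admissible, let $s\le R\le\infty$, and put $b=b_s\omega_R$. Then
\begin{equation}\label{monoeq}
\begin{split}
\frac d{dt}\A(s,k,R)\ge{}&\int\omega_Rb_s'\big(\tfrac74|Z_r|^2+\tfrac12P\big)-\frac12\int b'''|U|^2\\
&-\frac Ck\int_s^\infty\frac{|U|^2}{r^4}\,dr-C\int w_RG .
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{identity}, $\frac d{dt}\A=k^2\int b'J+k^2\int b\Re(\bar U\nu)$. Let $\mathcal E=\sqrt{\delta PG}+\delta G$. By \eqref{mu} and \eqref{D},
\begin{equation}\label{E}
g|Z|^2(|Z|+|D|)(|D|+|\mu_r|)\lesssim\mathcal E\lesssim\ep_0G .
\end{equation}
This lets us replace $U$ by $Z$ in the quartic terms.

\emph{Step 1: the flux.} From \eqref{J} and \eqref{E},
\[
k^2J=2|Z_r|^2+P-\tfrac12(|Z|^2)_{rr}+O(\ep_0G)+\partial_r\,O(G/k).
\]
Also, since $D=-Z_r/k+g\bar U\mu^2$,
\[
|U|^2-|Z|^2=2\Re(\bar ZD)+|D|^2=-k^{-1}(|Z|^2)_r+O(G/k^2).
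\]
Integrating by parts, we obtain
\begin{align*}
k^2\int b'J={}&\int b'\big(2|Z_r|^2+P+O(\ep_0G)\big)-\frac12\int b'''|U|^2\\
&+O\Big(\int\Big(\frac{|b''|}k+\frac{|b'''|}{k^2}\Big)G+\frac{|b''''|}k|Z|^2\Big).
\end{align*}
Let $\varpi=\omega_Rb_s'+w_R$. By \eqref{bs},
\[
b'=\omega_Rb_s'+O(w_R),\qquad |b^{(j+1)}|\lesssim(zr)^{-j}\varpi\quad(j\le3),\qquad \varpi\lesssim z^6/r .
\]
For any $\eta>0$, Young's inequality therefore gives
\[
\frac{|b''|}k+\frac{|b'''|}{k^2}\le\eta\varpi+\frac{C_\eta\varpi}{(kzr)^3}\le\eta\varpi+\frac{C'_\eta}{k^3r^4}.
\]
By \eqref{mu} and \eqref{D}, the last term and the $b''''$ term together contribute $O_\eta\big(k^{-1}\int_s^\infty r^{-4}|U|^2\big)$. We fix $\eta$ small.

\emph{Step 2: the source.} Put
\[
X=\int\frac br\,\delta G,\qquad Y=\int\frac br\,P .
\]
By \eqref{bs}, $X\lesssim\ep_0^2\int\omega_Rb_s'G$. In view of Step 1, it suffices to prove
\begin{equation}\label{source}
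k^2\int b\Re(\bar U\nu)\ge-CX .
\end{equation}
Write $\nu=g'\bar U\mu^2-2kg'|\mu|^2\mu+\tilde\nu$. Since $g'=-2g/r$, the two explicit terms contribute
\begin{equation}\label{good}
\int bg'\Re\big(\bar U^2Z^2-2\bar U|Z|^2Z\big)=2Y+O\big(\sqrt{XY}+X\big).
\end{equation}
From \eqref{Ric} we have $\LL(\bar U\mu^2)=(\bar U_r+k\bar U)\mu^2-2|U|^2\mu$. Together with \eqref{nu}, this gives
\[
\LL\tilde\nu=2g'\mu\big(2|U|^2-\bar UZ-|Z|^2\big)-g''\bar U\mu^2+2k(g'|\mu|^2\mu)_r-4kgg'\sigma|\mu|^2\mu .
\]
Set $H=\sqrt G/k$. By \eqref{D} and $kr\ge\Lambda_0$,
\[
|\LL\tilde\nu|\lesssim\frac{g|\mu|}r\big(H^2+|Z|H+\Lambda_0^{-1}|Z|^2\big).
\]
By \eqref{mu} and \eqref{L1}, the integral of $g|\sigma|$ over any interval of length $1/k$ in $[s,\infty)$ is $O(\ep_0^2)$. Solving for $\tilde\nu$ from infinity, we get $|\tilde\nu(r)|\lesssim\int_r^\infty e^{-k(y-r)/2}|\LL\tilde\nu(y)|\,dy$. By Fubini's theorem,
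\begin{equation}\label{rem}
k^2\int b|U||\tilde\nu|\lesssim\int\frac br\,g|Z|V\big(H^2+|Z|H+\Lambda_0^{-1}|Z|^2\big),
\end{equation}
where
\[
V(r)=\frac k{b(r)}\int_s^re^{-k(r-y)/2}b(y)|U(y)|\,dy .
\]
For $s\le y\le r$ we have $b(y)\le e^{k(r-y)/8}b(r)$. Hence \eqref{L1} gives $\sqrt g\,V\lesssim k\sqrt\delta$, and the $H^2$ term in \eqref{rem} is $O(X)$.

For the other terms, bound $V\le V_1+V_2$, where $V_1$ and $V_2$ have $|Z|$ and $|D|$ in place of $|U|$. Since $g/r$ and $\delta/r$ are decreasing, H\"older's inequality and Fubini's theorem yield
\[
\int\frac br\,gV_1^4\lesssim Y,\qquad \int\frac br\,\delta k^2V_2^2\lesssim X .
\]
Therefore $\int\frac br\,g|Z|^2V^2\lesssim X+Y$. Since $g|Z|^2(H+\Lambda_0^{-1}|Z|)^2\lesssim\delta G+\Lambda_0^{-2}P$, Cauchy--Schwarz bounds \eqref{rem} by $C(X+\sqrt{XY}+\Lambda_0^{-1}Y)$. Combining this with \eqref{good} and taking $\Lambda_0$ large proves \eqref{source}.
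\end{proof}

\subsection{Bounds on the Action}

\begin{lemma}\label{action}
Let $(s,k)$ be $\ep$-admissible, let $s\le R\le\infty$, and put $v=\sqrt{\omega_R}\,U\mathbf 1_{r>0}$. Then
\[
\frac{|\A(s,k,R)|}k\lesssim\int_\R\frac{k|\xi|}{k^2+\xi^2}|\hat v(\xi)|^2\,d\xi+\frac{m_R}{ks}+\ep^2\int_s^\infty\Big(\frac sr\Big)^{1/2}|v|^2\,dr .
\]
\end{lemma}

\begin{proof}
For $r\in\R$ let $f(r)=k\int_r^\infty e^{-k(y-r)}v(y)\,dy$, so that $v=f-f_r/k$. The integral equation for $\mu$, together with \eqref{mu} and $|\omega_R'|\lesssim\omega_R/s$, shows that for $r\ge s$,
\[
\big|\sqrt{\omega_R}\,Z-f\big|(r)\lesssim\Big(\delta(r)+\frac1{ks}\Big)\,k\int_r^\infty e^{-k(y-r)/2}|v(y)|\,dy .
\]
So, up to the last two terms in the claim, $\A/k$ equals $\int b_s\Im(\bar vf)=-k^{-1}\int b_s\Im(\bar f_rf)$. Because $|b_s|+s|b_s'|\lesssim1$,
\[
\Big|\int b_sf\bar f_r\Big|\le\|b_sf\|_{\Hh}\|f\|_{\Hh}\lesssim\|f\|_{\Hh}^2+s^{-1}\|f\|_{L^2}^2 .
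\]
Plancherel's theorem finishes the proof.
\end{proof}

The first term in Lemma \ref{action} sums over all dyadic $k$ to $O(m_R)$. The third sums over all dyadic $s$ to $O(m_R)$.

\section{Spacetime Bounds from the Mass}

We first choose a large $\Lambda\ge\Lambda_0$ and then a small $\ep_1\le\ep_0^2$. Until the final scaling argument we assume
\[
M\le\ep_1 .
\]
For $s\le1$ set
\[
k_s=\max(s^{-2},\Lambda^2).
\]
Then $(s,k)$ is admissible at all times whenever $k\ge k_s$. For $R\le1$ define the following functions of time:
\begin{gather*}
\gamma_R=R^2\int w_RG_{k_R},\qquad h_R=R\sum_{k\ge k_R}\frac1k\int w_RG_k,\\
q_R^2=\frac1R\int_{2R}^{8R}|U|^2\,dr,\qquad Q=\int r^{-1/2}\jb r^{-3}|U|^2 .
\end{gather*}
Roughly, $\gamma_R$ measures the energy near radius $R$ at frequencies below $k_R$, and $h_R$ measures the squared $H^{1/2}$ norm at higher frequencies.

\begin{lemma}\label{meaning}
Let $R\le1$ and $a_R=Z_{k_R}(2R)$. Then
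\begin{equation}\label{hardy}
\frac1R\int_{2R}^\infty\Big(\frac Rr\Big)^{7/2}|U-a_R|^2\,dr+q_R^4\lesssim\gamma_R .
\end{equation}
If $\chi$ is $C^1$, is supported in $[2,\infty)$, and obeys $|\chi|+|\chi'|\lesssim y^{-3/4}$, then
\begin{equation}\label{high}
\|\chi(\cdot/R)D_{k_R}\|_{\Hh}^2+k_R\|\chi(\cdot/R)D_{k_R}\|_{L^2}^2\lesssim h_R .
\end{equation}
\end{lemma}

\begin{proof}
For the first term in \eqref{hardy}, apply Hardy's inequality to $Z_{k_R}-a_R$ and \eqref{D} to $D_{k_R}$. For the second, $R^{-1}\int_{2R}^{8R}|Z_{k_R}|^4\lesssim\gamma_R$, while
\[
\Big(\frac1R\int_{2R}^{8R}|D_{k_R}|^2\,dr\Big)^2\lesssim\frac MR\cdot\frac{\gamma_R}{k_R^2R^2}\le\gamma_R .
\]
For \eqref{high}, assume $h_R<\infty$. Then $\chi(\cdot/R)D_{k_R}=\sum_{k\ge k_R}f_k$ in $L^2$, where $f_k=\chi(\cdot/R)(Z_{2k}-Z_k)$. By \eqref{D},
\[
k^{1/2}\|f_k\|_{L^2}+k^{-1/2}\|\partial_rf_k\|_{L^2}\lesssim c_k:=\Big(\frac Rk\int w_R(G_k+G_{2k})\Big)^{1/2}.
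\]
For $k\le k'$ this gives $|\langle f_k,f_{k'}\rangle_{\Hh}|+k_R|\langle f_k,f_{k'}\rangle_{L^2}|\lesssim(k/k')^{1/2}c_kc_{k'}$, and Schur's test applies.
\end{proof}

In the next two propositions we integrate over an arbitrary compact time interval. The bounds do not depend on the interval, and so they hold on $\R$.

\subsection{The Global Inequality}

\begin{proposition}\label{global}
If $\Lambda$ is large, then
\[
\int_\R\Big(Q+\sum_{R\le1}(\gamma_R+h_R)\Big)dt\lesssim_\Lambda M .
\]
\end{proposition}

\begin{proof}
Multiply \eqref{monoeq} for $\A(s,k_s,\infty)$ by $s^2$ and sum over $s\le1$. Since $s^2k_s\le\Lambda^2$ and $\sum_s(sk_s)^{-1}\lesssim1$, Lemma \ref{action} gives $\sum_ss^2|\A(s,k_s,\infty)|\lesssim_\Lambda M$. By \eqref{tele}, the third derivative terms add up to $-\frac12\int\beta'''|U|^2$. Since $s^2/k_s\le\Lambda^{-1/2}s^{7/2}$, the errors add up to $O(\Lambda^{-1/2}Q)$.

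All $s\in[1/\Lambda,1]$ have $k_s=\Lambda^2$, and so share one function $Z=Z_{\Lambda^2}$. For $r\ge2$ and $\Lambda$ large,
\[
\sum_{1/\Lambda\le s\le1}s^2b_s'=r\phi(r)-r\phi(2\Lambda r)\ge\tfrac9{10}\,r\phi(r).
\]
The function $\beta'''=(r\phi')'+\phi'$ is supported in $[2,\infty)$ and is $O(r^{-7/2})$. By \eqref{D}, replacing $|U|^2$ by $|Z|^2$ against it costs $O(\Lambda^{-2}(Q+\gamma_1))$. Splitting $\frac74=\frac1{12}+\frac53$, we see that the summed right-hand side of \eqref{monoeq} is at least
\begin{equation}\label{lower}
c\sum_{s\le1}\gamma_s+\int_2^\infty\Big(\tfrac32r\phi|Z_r|^2-\tfrac12\beta'''|Z|^2\Big)dr-C\Lambda^{-1/2}(Q+\gamma_1).
\end{equation}
Integrating by parts and using \eqref{phi}, the middle term equals
\[
\int_2^\infty\Big(\tfrac32r\phi|Z_r|^2+r\phi'\Re(\bar ZZ_r)+\tfrac12|\phi'||Z|^2\Big)dr\ge\frac1{12}\int|\phi'||Z|^2,
\]
because $r|Z||Z_r|\le\frac35r^2|Z_r|^2+\frac5{12}|Z|^2$.

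Let $K=\sum_s\gamma_s+\int|\phi'||Z|^2$. We claim that $Q\lesssim K$, uniformly in $\Lambda$. On $r\ge4$ this follows from $|\phi'|\sim r^{-7/2}$ and \eqref{D}. Next, \eqref{hardy} gives $|a_1|^2\lesssim K$ and $|a_R-a_{2R}|^2\lesssim\gamma_R+\gamma_{2R}$ for $R<1$. Therefore $q_R^2\lesssim|a_R|^2+\gamma_R\lesssim K\log(2/R)$. Summing against $R^{1/2}$ proves the claim.

For large $\Lambda$ the last term in \eqref{lower} is thus absorbed. Integrating in time gives $\int(Q+\sum_s\gamma_s)\,dt\lesssim_\Lambda M$.

To bound $h_R$, divide \eqref{monoeq} for $\A(R,k,\infty)$ by $k$ and sum over $k\ge k_R$. The pair $(R,k)$ is $\ep$-admissible with $\ep^2=\ep_1/(kR^2)$, so Lemma \ref{action} gives $\sum_k|\A(R,k,\infty)|/k\lesssim M$. The negative terms in \eqref{monoeq} sum to at most
\[
\frac C{k_R}\int_R^\infty R^{1/2}r^{-7/2}|U|^2\,dr\lesssim R^{-1/2}Q .
\]
Hence $\int h_R\,dt\lesssim_\Lambda R^{1/2}M$, which is summable over $R\le1$.
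\end{proof}

\subsection{The Local Inequality}
Proposition \ref{global} controls $\sum_Rq_R^4$. The integral of $|u|^3$ near the origin dominates $\sum_Rq_R^3$, so this is not yet enough. The quantity $\gamma_R$ sees a constant value of $U$ only through the quartic term. A weight that decays at infinity sees it quadratically, and with a good sign.

\begin{proposition}\label{local}
If $\Lambda$ is large and $\ep_1$ is small, then $\displaystyle\int_\R\sum_{R\le1}q_R^2\,dt\lesssim_\Lambda M$.
\end{proposition}

\begin{proof}
\emph{Step 1: concentration is rare.} Let $\mathcal T_R=\{t:m_R(t)\ge\frac12\ep_0^2R\}$. Since $\omega_R\sim\jb{r/R}^{-3/2}$,
\[
\frac{m_R}R\lesssim M+\sum_{\rho\le1}\min\Big(\frac\rho R,\frac R\rho\Big)^{1/2}q_\rho^2 .
\]
If $\ep_1$ is small, then by Cauchy--Schwarz the same sum with $q_\rho^4$ in place of $q_\rho^2$ is $\gtrsim1$ on $\mathcal T_R$. By \eqref{hardy} and Proposition \ref{global},
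\begin{equation}\label{rare}
\sum_{R\le1}|\mathcal T_R|\lesssim_\Lambda M .
\end{equation}

\emph{Step 2: times of small local mass.} Fix $R\le1$, and consider a time at which $m_R<\ep_0^2R$. Then $(s,\Lambda R/s^2)$ is admissible for every $s\le R$. Put
\[
\mathcal B_R=\sum_{s\le R}s^2\A(s,\Lambda R/s^2,R).
\]
By Lemma \ref{action} the sum converges absolutely, and $|\mathcal B_R|\lesssim\Lambda Rm_R$. Summing \eqref{monoeq} and using \eqref{tele}, we obtain, in the sense of distributions in time,
\begin{equation}\label{B}
\begin{split}
\frac d{dt}\mathcal B_R\ge{}&-\frac1{2R}\int(\beta\omega)'''(r/R)\,|U|^2-\frac C{\Lambda R}\int\jb{r/R}^{-4}|U|^2\\
&-C\Lambda R\sum_{k\ge\Lambda/R}\frac1k\int w_RG_k .
\end{split}
\end{equation}
Applying Lemma \ref{compare} to the terms with $k\le k_R$, the last line is $O_\Lambda(\gamma_R+h_R)$.

Since $\beta\omega=y^2/2$ on $(0,2]$, the function $(\beta\omega)'''$ is supported in $[2,\infty)$ and has integral $-1$. It is $O(y^{-9/2})$. By \eqref{hardy}, the first term on the right of \eqref{B} is therefore at least
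\[
\tfrac14|a_R|^2-C\gamma_R\ge cq_R^2-C'\gamma_R .
\]

\emph{Step 3: cutting off in time.} Choose a smooth $\eta_0:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac12]$ and is supported in $[0,1)$. Let $\eta(t)=\eta_0(m_R(t)/(\ep_0^2R))$ and $\psi_R=\psi(\cdot/R)$. Local conservation of mass gives
\[
R\Big|\frac{dm_R}{dt}\Big|=2\Big|\Im\int\overline{\psi_RU}\,(\psi_RU)_r\Big|\le2\|\psi_RU\|_{\Hh}^2\lesssim\frac{m_R}R+\gamma_R+h_R .
\]
Here we split $U=Z_{k_R}+D_{k_R}$, and used $\|f\|_{\Hh}^2\le\|f\|_{L^2}\|f_r\|_{L^2}$ for the first part and \eqref{high} for the second. On the support of $\eta'$ we have $m_R\sim R$ and $t\in\mathcal T_R$. Thus
\[
|\eta'\mathcal B_R|\lesssim_\Lambda\mathbf 1_{\mathcal T_R}+\gamma_R+h_R,\qquad
(1-\eta)q_R^2\le\mathbf 1_{\mathcal T_R}+q_R^4\lesssim\mathbf 1_{\mathcal T_R}+\gamma_R .
\]
Multiply \eqref{B} by $\eta$ and integrate by parts over a compact interval $I$. This yields
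\[
\int_Iq_R^2\,dt\le\frac C{\Lambda R}\int_I\!\int\jb{r/R}^{-4}|U|^2\,dr\,dt
+C_\Lambda\Big(RM+|\mathcal T_R|+\int_I(\gamma_R+h_R)\,dt\Big).
\]
Now sum over $R\le1$. Since $\sum_{R\le1}R^{-1}\jb{r/R}^{-4}\lesssim r^{-1}\jb r^{-3}$, the first terms add up to at most $C\Lambda^{-1}\int_I(Q+\sum_Rq_R^2)\,dt$. This is finite for a Schwartz solution, and for large $\Lambda$ the part containing $q_R$ is absorbed. Proposition \ref{global} and \eqref{rare} bound what remains.
\end{proof}

From now on $\Lambda$ is fixed.

\subsection{Proof of Theorem \ref{apriori}}

\begin{proof}
Suppose first that $M\le\ep_1$. Let $R\le1$ and write $U=Z+D$ with $k=k_R$. By \eqref{GN} and \eqref{high},
\[
\frac1R\|\psi(\cdot/R)D\|_{L^3}^3\lesssim\frac1R\,M^{1/2}k_R^{-1/2}h_R\le h_R .
\]
Since $|Z|^3\le|Z|^2+|Z|^4$, we deduce that for any $\chi\in C_c^\infty(2,8)$,
\[
\int_{4R}^{8R}\frac{|U|^3}r\,dr+\|\chi(\cdot/R)U\|_{\Hh(\R)}^2\lesssim_\chi q_R^2+\gamma_R+h_R .
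\]
Choose $\chi$ so that its dyadic dilates sum to one, and choose $\tilde\chi\in C_c^\infty(2,8)$ with $\tilde\chi\chi=\chi$. The map $(f_R)\mapsto\sum_R\tilde\chi(|x|/R)f_R$ is bounded from $\ell^2L^2(\R^3)$ to $L^2(\R^3)$. By Hardy's inequality it is also bounded from $\ell^2\dot H^1$ to $\dot H^1$, and hence from $\ell^2\Hh$ to $\Hh$. Let $\Xi(x)=\sum_{R\le1}\chi(|x|/R)$, which equals $1$ for $0<|x|\le4$. Propositions \ref{global} and \ref{local} give
\begin{equation}\label{unit}
\int_\R\Big(\|\Xi u\|_{\Hh(\R^3)}^2+\int_{|x|\le8}|u|^3\,dx\Big)dt\lesssim M .
\end{equation}

Next let $\theta$ be smooth and even, with $\theta=0$ on $|r|\le3$ and $\theta=1$ on $|r|\ge4$. Extend $U$ to be odd. Then $W=\theta U$ satisfies
\begin{equation}\label{W}
iW_t+W_{rr}=S+F,\qquad S=2\theta'U_r+\theta''U,\qquad F=\theta r^{-2}|U|^2U .
\end{equation}
The bounds above, with $R=1$, give $\|S\|_{L^2_tH^{-1/2}}\lesssim M^{1/2}$. We estimate $F$ by \eqref{GN} with $p=6$ on $3\le|r|\le4$, and by $\|r^{-2}U\|_{L^2(r\ge4)}^2\lesssim Q$ elsewhere. On any time interval this gives
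\[
\|F\|_{L^1_tL^2}\lesssim M^{3/2}+M^{1/2}\|W\|_{L^4_tL^\infty}^2 .
\]
If $\ep_1$ is small, Lemma \ref{linear} and a continuity argument show that $\|W\|_{L^4_tL^\infty(\R\times\R)}\lesssim M^{1/2}$. Therefore
\begin{equation}\label{SF}
\|S\|_{L^2_tH^{-1/2}(\R\times\R)}+\|F\|_{L^1_tL^2(\R\times\R)}\lesssim M^{1/2}.
\end{equation}

Finally let $M>0$ and $R>0$ be arbitrary. Apply \eqref{unit} to $u_\lambda$ from \eqref{scaling}, with $\lambda=\max(R,M/\ep_1)$. The dilates of $\zeta$ are uniformly bounded multipliers on $\Hh(\R^3)$. Undoing the scaling multiplies both time integrals by $\lambda^2$, so the left-hand side of \eqref{LS} is $O(\lambda^2\cdot M/\lambda)$. This proves \eqref{LS}. Similarly, \eqref{SF} with $\lambda=M/\ep_1$ gives \eqref{ext} with $C_0=4/\ep_1$.
\end{proof}

\section{Weak Solutions}

Let $u_0$ and $u^n$ be as in Theorem \ref{main}. Such sequences exist, because radial Schwartz functions are dense in the radial part of $L^2$. After one rescaling we may assume $M(u^n)\le\ep_1$ for all $n$.

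\subsection{Proof of Theorem \ref{main}: Existence}

\begin{proof}
By Theorem \ref{apriori}, $u^n$ is bounded in $L^\infty_tL^2_x$ and in $L^2_tH^{1/2}_{\rm loc}$. Let $\Omega=\R\times(\R^3\setminus\{0\})$. Radial symmetry and \eqref{GN} with $p=4$ show that $u^n$ is bounded in $L^4_{\rm loc}(\Omega)$. Hence $\partial_tu^n$ is bounded in $L^{4/3}_tH^{-2}_x$ locally in $\Omega$.

It follows that $t\mapsto\langle u^n(t),f\rangle$ is equicontinuous for each $f\in C_c^\infty(\R^3\setminus\{0\})$. Such $f$ are dense in $L^2$. So, along a subsequence, $u^n(t)\rightharpoonup u(t)$ for every $t$, where $u$ is radial and weakly continuous, $u(0)=u_0$, and $M(u(t))\le M(u_0)$.

By the Aubin--Lions lemma, $u^n\to u$ in $L^2_{\rm loc}(\Omega)$. Interpolating with the $L^4$ bound gives convergence in $L^3_{\rm loc}(\Omega)$. Thus $u$ solves the equation in $\Omega$. By lower semicontinuity, $u$ satisfies \eqref{LS} and \eqref{SF} with $M=M(u_0)$. In particular $|u|^3$ is locally integrable on $\R\times\R^3$. By Hardy's inequality, so is $|u|^2/|x|$.

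It remains to exclude a source at $x=0$. Let $\varphi\in C_c^\infty(\R\times\R^3)$ be supported in $|t|\le T$, and test the equation against $\theta(|x|/\rho)\varphi$. For small $\rho$, the terms in which a derivative falls on $\theta$ are bounded by
\[
\frac{C_\varphi}{\rho^2}\int_{-T}^T\!\int_{|x|\le4\rho}|u|\,dx\,dt\lesssim_\varphi\Big(\int_{-T}^T\!\int_{|x|\le4\rho}\frac{|u|^2}{|x|}\,dx\,dt\Big)^{1/2},
\]
which tends to zero with $\rho$. The other terms converge by dominated convergence. So $u$ is a global weak solution.
\end{proof}

\subsection{Proof of Theorem \ref{main}: Scattering}

\begin{proof}
The function $W=\theta U$ formed from the limit $u$ is weakly continuous in $L^2$ and satisfies \eqref{W} in the sense of distributions. It therefore satisfies Duhamel's formula. By Lemma \ref{linear},
\[
\big\|e^{-it_2\partial_r^2}W(t_2)-e^{-it_1\partial_r^2}W(t_1)\big\|_{L^2}\lesssim\|S\|_{L^2([t_1,t_2];H^{-1/2})}+\|F\|_{L^1([t_1,t_2];L^2)} .
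\]
By \eqref{SF} the right-hand side tends to zero as $t_1,t_2\to\pm\infty$. Hence $e^{-it\Delta}[\theta(|x|)u(t)]$ converges in $L^2(\R^3)$ to limits $u_\pm$.

We must still show that the mass in $|x|\le4$ tends to zero. Choose a smooth $\kappa\ge0$ that equals $1$ on $[0,4]$ and is supported in $[0,7]$, and put $\ell_n(t)=\int\kappa|U^n|^2$. If $\chi\in C_c^\infty(2,8)$ equals $1$ on $[4,7]$, then
\[
|\ell_n'(t)|=2\Big|\int\kappa'\Im(\overline{U^n}\,U^n_r)\Big|\lesssim\|\chi U^n(t)\|_{H^{1/2}}^2 .
\]
By Theorem \ref{apriori}, both $\ell_n$ and $\ell_n'$ are bounded in $L^1(\R)$. By Helly's theorem, a subsequence of $\ell_n$ converges at every time to a function $\ell$ of bounded variation, and $\ell$ is integrable by Fatou's lemma. Such a function tends to zero as $t\to\pm\infty$. Weak lower semicontinuity gives $\int\kappa|U(t)|^2\le\ell(t)$ for every $t$.

Thus $(1-\theta(|x|))u(t)\to0$ in $L^2$, and $\|u(t)-e^{it\Delta}u_\pm\|_{L^2}\to0$ as $t\to\pm\infty$.
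\end{proof}

\end{document}
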